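\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\pd}{\partial}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hodge filtrations and microlocal orders]{Hodge filtrations, microlocal orders, and the Hodge ideals of discriminants}
\author{Claude}
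\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F10, 14J17, 32S35, 20F55}
\keywords{Hodge ideals, Hodge filtration, characteristic cycle, $V$-filtration, discriminant}

\begin{abstract}
We prove that the Hodge filtration on a pure Hodge module agrees, up to a bounded error, with the filtration by microlocal order, which depends only on the underlying $\D$-module and the weight. For the intersection cohomology module of a $d$-dimensional variety the error is at most $d/2$, and this is optimal. For an arbitrary reduced divisor in dimension $n$, we determine the Hodge level of a rational function with poles along it, with error less than $n-1$, from roots of Bernstein--Sato polynomials. When the characteristic cycle of a mixed Hodge module is reduced there is no error, and we obtain an exact formula for the Hodge filtration. As an application, we compute all the Hodge ideals of the discriminant of every finite Coxeter group, including the discriminant of a polynomial in one variable. They are cut out by powers of Calogero--Moser operators.
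\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth complex variety of dimension $n$. The $\D$-module $M$ underlying a mixed Hodge module on $X$ carries a \defi{Hodge filtration} $F_\bullet M$ \cite{Sai88,Sai90}. Knowing it amounts to knowing the \defi{Hodge level}
\[
\lev(u)=\min\{k: u\in F_kM\}
\]
of each non-zero local section $u$. The basic example is $M=\OO_X(*Z)$, where $Z$ is a reduced divisor with local equation $f$. In this case the filtration is recorded by the \defi{Hodge ideals} of \cite{MP1},
\[
I_k(Z)=\{\varphi\in\OO_X:\ \varphi/f^{k+1}\in F_k\OO_X(*Z)\}.
\]

Perlman and Raicu computed these ideals for the generic determinant \cite{PR}, by combining the symmetry of the space of matrices with the Cohen--Macaulay property of $\gr^FM$. Their answer shows that the order of the pole is a poor guide to the Hodge level: for $m\times m$ matrices and $j\geq m$, the level of $\det^{-j}$ is $mj-\binom{m+1}{2}$. The purpose of this paper is to identify the invariant of the $\D$-module that does control the Hodge level, for arbitrary singularities and in the absence of a group action.

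Let $u$ be a section of $\OO_X(*Z)$ on an open set $U$. For a non-zero function $g$ on an open subset of $U$, let $b_{u,g}(s)$ be the monic polynomial of least degree such that $b_{u,g}(s)\,ug^s\in\D_X[s]\cdot ug^{s+1}$. We write $\rho(u)$ for the supremum of the roots of all the polynomials $b_{u,g}$.

\begin{theorem}\label{thm:divisor}
Let $Z$ be any reduced divisor and let $n\geq 2$. Every section $u$ of $\OO_X(*Z)$ which is not regular satisfies
\[
\rho(u)\ \leq\ \lev(u)\ <\ \rho(u)+n-1.
\]
In particular, $\lev(u)=\lceil\rho(u)\rceil$ when $n=2$.
\end{theorem}

The upper bound is obtained from functions $g$ that are Morse functions with respect to the characteristic variety $\Ch(M)$, and these make sense for every $M$. In Section~\ref{subsec:V} we use them to attach a number $v_\Lambda(u)$ to each irreducible component $\Lambda$ of $\Ch(M)$. It depends only on the $\D$-module. Informally, it is the leading exponent of $\hbar$ in the integrals $\int u\,e^{-g/\hbar}dx$, where $dg$ crosses $\Lambda$ at a general point.

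\begin{theorem}\label{thm:pure}
Let $M$ be a pure Hodge module of weight $w$, whose Hodge filtration starts in level $k_0$. Define the \defi{microlocal order} of a non-zero section by $\ord(u)=n-w/2-\min_\Lambda v_\Lambda(u)$. Then
\[
|\lev(u)-\ord(u)|\ \leq\ n-w/2-k_0.
\]
For the intersection cohomology module $IC_Y^H$ of a subvariety of dimension $d\geq 1$, the right side is $d/2$. No smaller constant works for all such $Y$.
\end{theorem}

The number $v_\Lambda$ is a version, in terms of $V$-filtrations, of the order along a Lagrangian studied in \cite{SKKO,KK}. Kashiwara and Kawai used orders to construct a canonical good filtration on regular holonomic modules. Before Hodge modules were introduced, Brylinski proposed this filtration as the Hodge filtration on intersection cohomology \cite{Bry}. Saito's filtration turned out to be a more delicate object (see \cite{Sai09}). Theorem~\ref{thm:pure} says that a filtration by order is nevertheless correct to within half the dimension. For a large class of modules it is exactly correct.

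\begin{theorem}\label{thm:exact}
Let $M$ be a mixed Hodge module whose characteristic cycle is reduced. For a component $\Lambda$ of $\Ch(M)$, let $w_\Lambda$ be the unique integer with $\Lambda\subseteq\Ch(\gr^W_{w_\Lambda}M)$. Then
\[
F_kM=\{u\in M:\ v_\Lambda(u)\geq n-w_\Lambda/2-k\mbox{ for all }\Lambda\}\quad\mbox{for }k\in\mathbb{Z}.
\]
\end{theorem}

The hypothesis holds for the localization at the determinant \cite{Rai}, and for Schubert varieties in Grassmannians \cite{BFL}. We show that it also holds for a classical family of hypersurfaces on which, in general, no group acts with finitely many orbits.

Let $W$ be a finite reflection group of a Euclidean space $V_\R$ of dimension $n$, with complexification $V$, and let $X=V/W\simeq\C^n$. For each mirror $H$ choose a unit normal vector, and write $\alpha_H$ and $\pd_H$ for the corresponding linear form and directional derivative. The \defi{discriminant} $Z\subset X$ is defined by $\Delta=\prod_H\alpha_H^2$. For the symmetric group, this is the discriminant of a monic polynomial of degree $n$.

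A \defi{flat} $L\subseteq V$ is an intersection of mirrors. We write $W_L$ for its pointwise stabilizer, $N_L$ for the number of mirrors containing it, and $e_L$ for the number of basic invariants of $W_L$ that have even degree. We let $\mathfrak m_L$ be the homogeneous maximal ideal of $\C[L^\perp]^{W_L}$. Finally, we consider the \defi{Calogero--Moser operator}
\[
D_{L,k}=\nabla^2-(2k+1)\sum_{H\supseteq L}\frac{1}{\alpha_H}\,\pd_H,
\]
where $\nabla^2$ is the Laplacian of $V$. It acts on $\C[V]^{W_L}$.

\begin{theorem}\label{thm:disc}
For $k\geq 0$, a polynomial $\varphi\in\C[V]^W$ belongs to $I_k(Z)$ if and only if for every flat $L$, every $i\geq 0$ and every $\psi\in\mathfrak m_L^i$ we have
\begin{equation}\label{eq:disc}
\left(D_{L,k}^{\,j}(\psi\varphi)\right)\Big|_L=0\quad\mbox{ for }\ 0\leq j<i+(N_L-1)\cdot k+\frac{N_L-e_L}{2}.
\end{equation}
\end{theorem}

To illustrate the formula, let $W=S_3$ act on the plane. In polar coordinates the invariants are $q_2=r^2$ and $q_3=r^3\cos3\theta$, and $Z$ is the cusp $q_3^2=q_2^3$. Only $L=0$ imposes conditions, and for $k=2$ the range in \eqref{eq:disc} is $j<i+5$. One finds
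\[
I_2(Z)=(q_3^3,\ q_2^3q_3,\ q_2^2q_3^2,\ q_2^4+3q_2q_3^2),
\]
in agreement with \cite[Section~10]{MP2}. The coefficient $3$ comes from the single equation $D_{0,2}^4\varphi=0$ in degree $8$. In particular, these ideals are not intersections of symbolic powers, in contrast to the case of the determinant.

The term $e_L$ in \eqref{eq:disc} comes from the weight filtration. Let $\Lambda_L$ be the conormal variety of the image of $L$ in $X$.

\begin{theorem}\label{thm:weights}
For the discriminant $Z$, the characteristic cycle of $\OO_X(*Z)$ is $\sum\Lambda_L$, the sum being over the $W$-orbits of flats. Moreover, $w_{\Lambda_L}=n+e_L$.
\end{theorem}

There are exact general formulas for Hodge ideals in terms of the $V$-filtration along $f$ itself \cite{MP3,DY}, and they lead to algorithms \cite{LP}. That filtration has been made explicit for multiplicity-free group actions in \cite{LY}. For a class of free divisors that includes discriminants, the Hodge filtration is expressed in \cite{CNS,BD} through left ideals of differential operators. Our approach does not use the $V$-filtration along $f$. Following the idea of \cite[Theorem~3.1]{PR}, we use the Cohen--Macaulay property to detect the symbol of a section at a general point of $\Ch(M)$. There we compare the Hodge filtration with the $V$-filtration along a Morse function. This comparison is modeled on the results of Varchenko and of Scherk and Steenbrink on the Brieskorn lattice \cite{Var,SS}.

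\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} defines test functions, orders and spectra. Section~\ref{sec:level} proves Theorems~\ref{thm:divisor}--\ref{thm:exact}. Section~\ref{sec:laplace} explains how to compute orders and weights from Laplace integrals, and Section~\ref{sec:disc} applies this to discriminants.

\section{Preliminaries}\label{sec:prelim}

We work with left $\D$-modules and with algebraic mixed Hodge modules with rational coefficients. As in \cite{PR}, the module $IC_Y^H$ has weight $\dim Y$, and its Hodge filtration starts in level $n-\dim Y$. Given local coordinates $x_1,\dots,x_n$, we write $\pd_i$ for the partial derivatives and $y_i$ for their symbols. When $u$ is a section on an open set $U$, we only consider the components $\Lambda$ that meet $T^*U$.

\subsection{Characteristic cycles, test functions}\label{subsec:test}

Let $M$ be a mixed Hodge module with characteristic cycle $\sum m_\Lambda\Lambda$. The sheaf $\gr^FM$ on $T^*X$ is Cohen--Macaulay of dimension $n$ \cite[Lemme~5.1.13]{Sai88}. Hence the support of a non-zero section of $\gr^FM$ is a union of components $\Lambda$.

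Let $\zeta\in\Lambda$ be a smooth point of $\Ch(M)$, lying over $z\in X$. A \defi{test function} for $\Lambda$ at $\zeta$ is an element $g\in\OO_{X,z}$ with $g(z)=0$, such that the graph of $dg$ meets $\Lambda$ transversally at $\zeta$. Test functions exist at every such $\zeta$, since it is enough to choose the quadratic part of $g$ generically.

For a regular holonomic module, the vanishing cycles $\phi_gM$ are supported at points where $dg$ lies in $\Ch(M)$. For a test function they are therefore supported at $z$, after shrinking $X$. By the index formula, their length is $m_\Lambda$ \cite{Gin,KS}.

\subsection{The $V$-filtration, orders}\label{subsec:V}

For a function $g$, the direct image of $M$ along the graph of $g$ is $M_g=\bigoplus_{j\geq0}M\pd_t^j\delta$, with
\begin{equation}\label{eq:graph}
\pd_i(u\pd_t^j\delta)=(\pd_iu)\pd_t^j\delta-(\pd_ig)u\pd_t^{j+1}\delta,\qquad t(u\pd_t^j\delta)=gu\pd_t^j\delta-ju\pd_t^{j-1}\delta.
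\end{equation}
We set $F_pM_g=\bigoplus_jF_{p-j}M\,\pd_t^j\delta$. We write $V^\bullet$ for the Kashiwara--Malgrange filtration of $M_g$, indexed so that $\pd_tt-\beta$ is nilpotent on $\gr_V^\beta$. Each $V^\beta$ is finitely generated over $\D_X[t,\pd_tt]$, we have $tV^\beta=V^{\beta+1}$ for $\beta>0$, and $\phi_gM=\bigoplus_{0\leq\beta<1}\gr_V^\beta$. By \cite[3.2.1]{Sai88} and \cite[Section~2]{Sai90},
\begin{equation}\label{eq:dt}
\pd_t:F_p\gr_V^\beta\lra F_{p+1}\gr_V^{\beta-1}\mbox{ is an isomorphism for }\beta<1.
\end{equation}
When $M=\OO_X(*Z)$, we have $u\delta\in V^\beta$ if and only if all the roots of $b_{u,g}$ are $\leq-\beta$ \cite{Sab}.

For a test function $g$ and $u\in M_z$ we define, in the spirit of \cite{Sai94},
\[
v_g(u)=\sup\{\beta:\ u\pd_t^j\delta\in V^{\beta-j}\mbox{ for }j\gg0\}.
\]
If $u\delta\in V^\beta$ then $v_g(u)\geq\beta$. If in addition $\beta<1$ and $u\delta\notin V^{>\beta}$, then $v_g(u)=\beta$ by \eqref{eq:dt}. We let $v_\Lambda(u)$ be the supremum of the numbers $\beta$ with the following property: there is a dense open subset of $\Lambda$ such that $v_g(u)\geq\beta$ for every test function $g$ at a point of that subset.

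\subsection{The spectrum of a test function}\label{subsec:spectrum}

Let $g$ be a test function for $\Lambda$. For $\beta<1$ we set
\[
H^\beta=\gr_V^\beta\Big/\sum_i\pd_i\gr_V^\beta,
\]
with the induced filtration $F$. Since $\phi_gM$ is a mixed Hodge module supported at $z$, it is the direct image of a mixed Hodge structure (see \cite[Lemme~3.2.6]{Sai88}). Together with \eqref{eq:dt}, this gives
\begin{equation}\label{eq:free}
\gr^F\gr_V^\beta\simeq\gr^FH^\beta\otimes\C[\pd_1,\dots,\pd_n]\quad\mbox{for }\beta<1.
\end{equation}
The \defi{spectrum} $\Sp(M,g)$ is the multiset in which $\alpha\in\mathbb Q$ has multiplicity $\dim\gr_p^FH^{\alpha-p}$, where $p$ is any integer with $\alpha-p<1$. This is independent of $p$ by \eqref{eq:dt}. The spectrum has $m_\Lambda$ elements. Since $\phi_g$ is exact and morphisms of mixed Hodge modules are strict, it is the union of the multisets $\Sp(\gr^W_wM,g)$, some of which may be empty.

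\begin{lemma}\label{lem:spectrum}
Suppose that $M$ is pure of weight $w$ and that $F_{k_0-1}M=0$. Then $\Sp(M,g)$ is symmetric about $n-w/2$, and it is contained in $[k_0,\,2n-w-k_0]$. The endpoints do not occur if $M$ has no summand supported at a point.
\end{lemma}

\begin{proof}
By \cite[5.1.6]{Sai88}, the spaces $H^0$ and $\bigoplus_{0<\beta<1}H^\beta$ are mixed Hodge structures. Their weight filtrations are the monodromy filtrations centered at $w$ and $w-1$ respectively. With our indexing, $F_pH^\beta$ is the step $F^{n-p}$ of the Hodge filtration when $\beta=0$, and the step $F^{n-1-p}$ when $0<\beta<1$.

Hodge symmetry and the powers of the logarithm of the unipotent monodromy now give
\[
\dim\gr_F^qH^0=\dim\gr_F^{w-q}H^0,\qquad \dim\gr_F^qH^\beta=\dim\gr_F^{w-1-q}H^{1-\beta}\ \mbox{ for }0<\beta<1.
\]
In both cases the corresponding spectral numbers add up to $2n-w$, which proves the symmetry.

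Write an element of the spectrum as $\alpha=p+\beta$ with $0\leq\beta<1$. Then $F_pM_g\neq0$, so $\alpha\geq k_0$. Suppose that no summand of $M$ is supported at a point. Then near $z$ no summand is supported in $g^{-1}(0)$, since such a summand would lie in $\phi_gM$. It follows that $F_{k_0}\gr_V^0=\pd_tF_{k_0-1}\gr_V^1=0$ \cite[5.1.4]{Sai88}, so $\alpha\neq k_0$. The statements about the upper endpoint follow by symmetry.
\end{proof}

\section{Hodge levels and microlocal orders}\label{sec:level}

In this section we prove the following comparison, and deduce Theorems~\ref{thm:divisor}--\ref{thm:exact} from it and from its proof.

\begin{theorem}\label{thm:compare}
Let $M$ be a mixed Hodge module. For each component $\Lambda$ of $\Ch(M)$, let $[a_\Lambda,b_\Lambda]$ be an interval containing $\Sp(M,g)$ for every test function $g$ for $\Lambda$. Then every non-zero section $u$ satisfies
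\[
\max_\Lambda\,\bigl(a_\Lambda-v_\Lambda(u)\bigr)\ \leq\ \lev(u)\ \leq\ \max_\Lambda\,\bigl(b_\Lambda-v_\Lambda(u)\bigr).
\]
\end{theorem}

\subsection{A single test function}

Fix a test function $g$ for $\Lambda$ at $\zeta$, and replace all sheaves on $X$ by their stalks at $z$. We restrict $\gr^FM$ to the graph of $dg$:
\[
\Omega_g=\gr^FM\Big/\sum_i(y_i-\pd_ig)\gr^FM.
\]
This module is supported at $\zeta$, where the functions $y_i-\pd_ig$ restrict to a regular system of parameters on $\Lambda$. Since $\gr^FM$ is Cohen--Macaulay, the length of $\Omega_g$ equals the multiplicity of $\gr^FM$ with respect to these parameters. Thus
\begin{equation}\label{eq:dim}
\dim\Omega_g=m_\Lambda.
\end{equation}
For $u\in F_kM$ we write $[u]_k\in\Omega_g$ for the image of the symbol of $u$ in $\gr_k^FM$.

\begin{lemma}\label{lem:single}
Let $\alpha_-$ and $\alpha_+$ be the smallest and largest elements of $\Sp(M,g)$, let $u\in F_kM$, and let $p\gg0$.

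(a) We have $u\pd_t^{p-k}\delta\in V^{\alpha_--p}$. In particular, $v_g(u)\geq\alpha_--k$.

(b) If $[u]_k\neq0$ then $u\pd_t^{p-k}\delta\notin V^{>\alpha_+-p}+\sum_i\pd_iM_g$. In particular, $v_g(u)\leq\alpha_+-k$.
\end{lemma}

\begin{proof}
Each $F_pM_g$ is a finitely generated $\OO_{X,z}$-module, so it lies in some step of the $V$-filtration. If $\beta<\alpha_--p$ then $F_pH^\beta=0$, and so $F_p\gr_V^\beta=0$ by \eqref{eq:free}. Therefore $F_pM_g\subseteq V^{\alpha_--p}$, which proves (a).

For (b), let $Q_p=M_g/V^{>\alpha_+-p}$, with the induced filtrations $F$ and $V$. The graded $\C[\pd_1,\dots,\pd_n]$-module $\gr^FQ_p$ has a filtration, finite in each degree, whose quotients are the modules \eqref{eq:free} for $\beta\leq\alpha_+-p$. It is therefore free. Its space of generators of degree $p$,
\[
E_p=\gr_p^FQ_p\Big/\sum_i\pd_i\gr_{p-1}^FQ_p,
\]
has a filtration with quotients $\gr_p^FH^\beta$ for $\beta\leq\alpha_+-p$. Every element of the spectrum is accounted for in this way, so $\dim E_p=m_\Lambda$. By \eqref{eq:dt}, the maps $\pd_t:E_p\to E_{p+1}$ are isomorphisms.

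We identify $\gr_p^FM_g$ with $\bigoplus_{j\leq p}\gr_j^FM$. By \eqref{eq:graph}, the operator $\pd_t$ then becomes the inclusion, and $\pd_i$ becomes multiplication by $y_i-\pd_ig$. The surjections $\gr_p^FM_g\to E_p$ thus induce a surjection
\[
\Omega_g\lra\varinjlim E_p.
\]
By \eqref{eq:dim} it is an isomorphism. So if $[u]_k\neq0$, then $u\pd_t^{p-k}\delta$ has non-zero image in $E_p$.

Finally, a homogeneous basis of $\gr^FQ_p$ lifts to a filtered basis of $Q_p$ over $\C[\pd_1,\dots,\pd_n]$. Hence $F_pQ_p\cap\sum_i\pd_iQ_p=\sum_i\pd_iF_{p-1}Q_p$, and the elements of this space map to zero in $E_p$. This proves (b).
\end{proof}

\subsection{Varying the test function}

\begin{lemma}\label{lem:vary}
Let $u\in F_kM$ be a section whose symbol has support containing $\Lambda$. Let $g_0$ be a test function for $\Lambda$, and choose coordinates $x_1,\dots,x_n$ near its base point. For every $\zeta$ in a dense open subset of $\Lambda$, there is a test function at $\zeta$ of the form $g=g_0+c_0+\sum_ic_ix_i$, with $c_0,\dots,c_n\in\C$, such that $[u]_k\neq0$ in $\Omega_g$.
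\end{lemma}

\begin{proof}
The functions $y_i-\pd_ig_0$ define a map $c$ from an open subset of $T^*X$ to $\C^n$. Its fibers are the graphs of the differentials of the functions $g_0+\sum_ic_ix_i$. Since $g_0$ is a test function, there is an open set $T$ meeting $\Lambda$ such that $\Ch(M)\cap T=\Lambda\cap T$ is \'etale over $\C^n$. Each $\zeta\in\Lambda\cap T$ then determines a test function $g$ of the required form.

Let $G=\gr^FM|_T$, and let $G'\subseteq G$ be the subsheaf generated by the symbol of $u$. By generic flatness, $G/G'$ is flat over a dense open subset of $\C^n$. If $c(\zeta)$ lies in this subset, the inclusion $G'\subseteq G$ remains injective on the fiber of $c$ through $\zeta$. The stalk at $\zeta$ of the restriction of $G$ is $\Omega_g$. That of $G'$ is generated by $[u]_k$, and it is non-zero by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
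Let $k=\lev(u)$. Lemma~\ref{lem:single}(a) gives $v_\Lambda(u)\geq a_\Lambda-k$ for every $\Lambda$, which is the first inequality. The symbol of $u$ in $\gr^F_kM$ is non-zero, so its support contains some component $\Lambda$. By Lemmas~\ref{lem:vary} and~\ref{lem:single}(b), every dense open subset of $\Lambda$ carries a test function with $v_g(u)\leq b_\Lambda-k$. Hence $v_\Lambda(u)\leq b_\Lambda-k$, which gives the second inequality.
\end{proof}

\subsection{Pure modules, reduced cycles, and divisors}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
By Lemma~\ref{lem:spectrum} we may apply Theorem~\ref{thm:compare} with $[a_\Lambda,b_\Lambda]=[k_0,2n-w-k_0]$, and this gives the inequality. For $IC_Y^H$ we have $w=d$ and $k_0=n-d$, so the bound is $d/2$.

To see that it is optimal, take $a>d$ and $n=2d$. Let $Y$ be the image of the finite injective map
\[
\eta:\C^d\lra\C^{2d},\qquad \eta(\tau)=(\tau_1^a,\dots,\tau_d^a,\tau_1^{a+1},\dots,\tau_d^{a+1}),
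\]
so that $M=IC_Y^H$ is the direct image of the trivial Hodge module, and $k_0=d$. Suppose that $g(0)=0$ and that the first $d$ coordinates of $dg(0)$ are non-zero. Then $g\circ\eta$ is a Fermat polynomial of degree $a$ plus terms of higher order. It has an isolated critical point, with smallest spectral number $d/a$. Vanishing cycles commute with finite direct images, so $\Lambda=T_0^*\C^{2d}$ is a component of $\Ch(M)$, and $F_d\gr_V^{d/a}M_g\neq0$.

Since $F_dM_g=(F_dM)\delta$, one member $u$ of a fixed finite set of generators of $F_dM$ satisfies $v_g(u)\leq d/a$. As the set is finite, some $u$ does so for test functions at a dense set of points of $\Lambda$. For this $u$ we get $v_\Lambda(u)\leq d/a$, and therefore $\ord(u)-\lev(u)\geq d/2-d/a$. We conclude by letting $a$ go to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
If $g$ is a test function for $\Lambda$, then $\Sp(M,g)=\Sp(\gr^W_{w_\Lambda}M,g)$ has one element. By the symmetry in Lemma~\ref{lem:spectrum}, this element is $n-w_\Lambda/2$. We can therefore take $a_\Lambda=b_\Lambda=n-w_\Lambda/2$ in Theorem~\ref{thm:compare}.
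\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
Let $M=\OO_X(*Z)$ and $k=\lev(u)$. For any function $g$ we have $F_{-1}M_g=0$, so \eqref{eq:dt} gives $F_k\gr_V^\beta=0$ for $\beta<-k$. Hence $u\delta\in V^{-k}$, and $\rho(u)\leq k$.

Taking $g$ to be an equation of $Z$ near a general pole of $u$, we see that $\rho(u)\geq0$. The second inequality is therefore clear when $k=0$. If $k\geq1$ then $\gr_k^FM$ is supported on $Z$. By Lemmas~\ref{lem:vary} and~\ref{lem:single}(b), there is then a test function $g$, for a component other than the zero section, such that
\[
-\rho(u)\leq v_g(u)\leq\alpha_+-k.
\]
It remains to check that $\alpha_+<n-1$. The lowest weight piece $\gr_n^WM=\OO_X$ does not contribute to the spectrum of $g$. The piece $\gr_{n+1}^WM$ is the sum of the modules $IC^H_{Z_i}(-1)$ over the components $Z_i$ of $Z$, so it has no summand supported at a point. Lemma~\ref{lem:spectrum} with $k_0=0$ shows that its spectral numbers are $<n-1$, and that those of the higher weight pieces are $\leq n-2$.
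\end{proof}

\section{Laplace integrals and the weight filtration}\label{sec:laplace}

To apply Theorem~\ref{thm:exact} one needs to know the orders and the weights. In this section we show that both can be read off from any formal model of the integrals $\int u\,e^{-g/\hbar}dx$.

\subsection{Laplace functionals}

Fix $g\in\OO_{X,z}$ with $g(z)=0$, and coordinates near $z$. We write $\val$ for the smallest exponent of $\hbar$ in a series. A \defi{Laplace functional} on a $\D$-module $M$ is a linear map $\Phi:M_z\to\C((\hbar^{1/2}))$ such that for all $u\in M_z$:
\begin{itemize}
\item[(L1)] $\Phi(\pd_iu)=\hbar^{-1}\Phi((\pd_ig)u)$ for $i=1,\dots,n$;
\item[(L2)] $\Phi(gu)=\hbar^2\pd_\hbar\Phi(u)$;
\item[(L3)] $\val\Phi(hu)$ is bounded below for $h\in\OO_{X,z}$.
\end{itemize}

\begin{lemma}\label{lem:laplace}
Let $\Phi$ be a non-zero Laplace functional on a regular holonomic module $M$, whose $V$-filtration along $g$ is indexed by $\mathbb Q$.

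(a) We have $dg(z)\in\Ch(M)$.

\noindent Suppose further that $M$ is a mixed Hodge module, that $g$ is a test function for $\Lambda$, and that $m_\Lambda=1$.

(b) If $u\in F_kM_z$ then $\val\Phi(u)\geq n-w_\Lambda/2-k$, with equality when $[u]_k\neq0$.

(c) $\Phi$ is non-zero on every submodule whose characteristic variety contains $\Lambda$.
\end{lemma}

\begin{proof}
Extend $\Phi$ to $M_g$ by $\Phi(u\pd_t^j\delta)=\hbar^{-j}\Phi(u)$. By \eqref{eq:graph}, the extension vanishes on $\sum_i\pd_iM_g$, and it carries $\pd_t$, $t$ and $\pd_tt$ to $\hbar^{-1}$, $\hbar^2\pd_\hbar$ and $\hbar\pd_\hbar$. Let $\ell(\beta)$ be the infimum of $\val\Phi$ on $V^\beta$. By (L3) and the finite generation of $V^\beta$, we have $\ell(\beta)>-\infty$. Since $tV^\beta=V^{\beta+1}$ for $\beta>0$, we also have $\ell(\beta)\to\infty$ as $\beta\to\infty$.

Suppose that $\ell(\beta)$ is finite. Let $\gamma\geq\beta$ be maximal with $\ell(\gamma)=\ell(\beta)$, and choose $m\in V^\gamma$ with $\val\Phi(m)=\ell(\beta)$. A power of $\pd_tt-\gamma$ sends $m$ into $V^{>\gamma}$, so a power of $\hbar\pd_\hbar-\gamma$ kills the leading term of $\Phi(m)$. This forces $\ell(\beta)=\gamma$.

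We draw two conclusions. First, $\val\Phi\geq\beta$ on $V^\beta$ for all $\beta$. Second, for $\gamma$ as above and $j\gg0$, the coefficient of $\hbar^{\gamma-j}$ in $\Phi$ defines a linear form on $H^{\gamma-j}$, which is non-zero on $\pd_t^jm$. In particular $(\phi_gM)_z\neq0$, proving (a).

Now suppose that $m_\Lambda=1$, so that the spectrum consists of $\alpha=n-w_\Lambda/2$. Then $\gamma\equiv\alpha$ modulo $\mathbb Z$, and for $p\gg0$ the coefficient of $\hbar^{\alpha-p}$ is an isomorphism $H^{\alpha-p}\simeq\C$. Part (b) follows from Lemma~\ref{lem:single}. A submodule as in (c) has the same $\gr_V^\beta$ as $M$ for $\beta<1$, so (c) follows as well.
\end{proof}

\subsection{Weights from poles}

Let $M=\OO_X(*Z)$, where $Z$ has equation $f$. Set $A=\C[s]_{(s)}$ and
\[
\mc M=(M\otimes A)f^s,\qquad\mc N=(\D_X\otimes A)f^s\subseteq\mc M,\qquad\Psi=\mc M/\mc N.
\]
Then $\mc M/s\mc M=M$, and $\Psi$ is the module of unipotent nearby cycles of $f$. The weight filtration of $M$ is its Jantzen filtration (see \cite[Section~5]{BB} and \cite[2.11]{Sai90}), that is,
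\begin{equation}\label{eq:jantzen}
W_{n+j}M\mbox{ is the image in }M\mbox{ of }\{m\in\mc M:s^jm\in\mc N\},\quad\mbox{for }j\geq0.
\end{equation}
Equivalently, multiplication by $s^j$ induces an isomorphism $M/W_{n+j}M\simeq s^j\Psi/s^{j+1}\Psi$. The next lemma is a version of Gyoja's description of weights by microlocal $b$-functions \cite{Gyo}.

\begin{lemma}\label{lem:pole}
Let $g$ be a test function for a component $\Lambda$ with $m_\Lambda=1$. Let $J:\mc M_z\to\C((s))((\hbar^{1/2}))$ be an $A$-linear map satisfying (L1) and (L3), such that $J(gm)=(\hbar^2\pd_\hbar+Ns\hbar)J(m)$ for some constant $N$. Assume that $J$ has no pole at $s=0$ on $\OO_{X,z}f^s$, and that $J(f^s)|_{s=0}\neq0$. If the largest order of a pole of $J$ at $s=0$ is $\nu<\infty$, then $w_\Lambda=n+\nu$.
\end{lemma}

\begin{proof}
By (L1), the map $J$ has no pole on $\mc N_z$. The map $\Phi=(s^\nu J)|_{s=0}$ is a non-zero Laplace functional on $M$, and by \eqref{eq:jantzen} it vanishes on $W_{n+\nu-1}M$. Lemma~\ref{lem:laplace}(c) gives $w_\Lambda\geq n+\nu$.

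On the other hand, $J|_{s=0}$ is a non-zero Laplace functional on
\[
\mc N/(\mc N\cap s^{\nu+1}\mc M)=\ker\left(\mc M/s^{\nu+1}\mc M\lra\Psi/s^{\nu+1}\Psi\right).
\]
This module is an iterated extension of subquotients of $M$, so by Lemma~\ref{lem:laplace}(a) its characteristic variety contains $\Lambda$. The multiplicity of $\Lambda$ in $\Psi/s^{\nu+1}\Psi$ is therefore at most $\nu$. Its multiplicities in the modules $s^j\Psi/s^{j+1}\Psi$ are non-increasing in $j$, so $\Lambda$ does not occur in $s^\nu\Psi/s^{\nu+1}\Psi\simeq M/W_{n+\nu}M$. Hence $w_\Lambda\leq n+\nu$.
\end{proof}

\begin{remark}
Take $f=\det$ on $m\times m$ matrices, and let $\Lambda$ be the cotangent space at the origin. One obtains $J$ by integrating over the cone of positive Hermitian matrices. On the isotypic component of highest weight $\lambda$, the integral is a non-zero multiple of $\hbar^{|\lambda|+m^2}\prod_i\Gamma(s+\lambda_i+m-i+1)$ \cite[Chapter~VII]{FK}. The largest pole order is $m$, attained exactly when $\lambda_1\leq-m$. Thus $w_\Lambda=m^2+m$, and for such $\lambda$ the inequality in Lemma~\ref{lem:laplace}(b) reads $|\lambda|\geq-\binom{m+1}2-k$. This agrees with the case $p=0$ of \cite[Theorems~1.2 and~1.3]{PR}.
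\end{remark}

\section{The weight filtration and Hodge ideals for discriminants}\label{sec:disc}

We now let $X=V/W$, let $Z$ be the discriminant, and let $M=\OO_X(*Z)$. For a flat $L$ we choose real basic invariants $q_1,\dots,q_c$ of $W_L$ on $L^\perp$, of degrees $d_1,\dots,d_c\geq2$. We take the quadratic ones to be the squared norms on the irreducible summands of $L^\perp$. Together with orthonormal coordinates $x_i$ on $L$, they form coordinates on $X_L=V/W_L=L\times\C^c$.

The map $X_L\to X$ is \'etale at the general point of $L\times\{0\}$. There it pulls $\Delta$ back to a unit times $\Delta_L=\Pi_L^2$, where $\Pi_L=\prod_{H\supseteq L}\alpha_H$. The Hodge and weight filtrations commute with \'etale pull-back, so we may study $\Lambda_L$ on $X_L$.

\subsection{The characteristic cycle}\label{subsec:cc}

By the local product structure and induction on the rank, every component of $\Ch(M)$ is one of the $\Lambda_L$. We claim that each $\Lambda_L$ has multiplicity one. It suffices to treat the case when $L=0$ is a flat, and then we need to show that $\phi_gM$ has length one for a general linear form $g=\sum a_iq_i$.

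Let $\pi:V\to X$ be the quotient map, and let $M'$ be the localization of $\OO_V$ along the mirrors. Since $\pi$ is a covering of degree $|W|$ over $X\setminus Z$, the characteristic cycle of $\pi_+M'$ is $|W|$ times that of $M$. It is therefore enough to show that $\phi_{g\circ\pi}M'$ has length $|W|$.

The composition factors of $M'$ are the modules $IC_{L'}$, where $L'$ ranges over the flats. They occur with multiplicities $|\mu(V,L')|$, where $\mu$ is the M\"obius function. The quadratic part of $g\circ\pi$ is non-degenerate on every flat, because this holds when the $a_i$ are positive. Each composition factor thus contributes one to the length. The total $\sum_{L'}|\mu(V,L')|$ is the number of chambers \cite{Zas}, which is $|W|$.

\subsection{Gaussian integrals and the weights}\label{subsec:gauss}

The Macdonald--Mehta--Opdam identity \cite{Opd,Eti} states that for $\operatorname{Re}\kappa\geq0$,
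\begin{equation}\label{eq:mehta}
\mc I(\kappa):=\int_{V_\R}|\Pi_L|^{2\kappa}e^{-|v|^2}dv=C_0\,C_1^{\kappa}\prod_{i=1}^c\frac{\Gamma(1+d_i\kappa)}{\Gamma(1+\kappa)},
\end{equation}
where $C_0,C_1$ are positive constants. We use the right side to extend $\mc I$ meromorphically. It is finite and non-zero at $\kappa=1/2$. At each of $\kappa=-1/2,-3/2,\dots$ it has a pole of order exactly $e_L$, with one simple pole coming from each even $d_i$.

Let $\nabla^2_\kappa=\nabla^2+2\kappa\sum_{H\supseteq L}\alpha_H^{-1}\pd_H$, so that $D_{L,k}=\nabla^2_{-k-1/2}$. For a homogeneous $P\in\C[V]^{W_L}$, integration by parts against the measure in \eqref{eq:mehta} gives $\int\nabla_\kappa^2P=2\deg(P)\int P$. Iterating and rescaling, we obtain for $z\in L$, $\hbar>0$ and any $P\in\C[V]^{W_L}$ that
\begin{equation}\label{eq:heat}
\int_{V_\R}P(z+v)\,|\Pi_L(v)|^{2\kappa}e^{-|v|^2/\hbar}dv=\mc I(\kappa)\,\hbar^{n/2+\kappa N_L}\sum_{j\geq0}\frac{\hbar^j}{4^jj!}\,\bigl((\nabla^2_\kappa)^jP\bigr)(z).
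\end{equation}

On $X_L$ we consider the functions
\[
g_{z,a}=\sum_i(x_i-z_i)^2+\sum_{i=1}^ca_iq_i,\qquad z\in L,\ a\in\C^c.
\]
For general $(z,a)$ they are test functions for $\Lambda_L$, based at $(z,0)$. Any two of them differ by an affine function of the coordinates, so they form a family as in Lemma~\ref{lem:vary}. We restrict to the region where $\operatorname{Re}a_i>0$ for the quadratic $q_i$, which meets every dense Zariski open set. For $P\in\OO_{X_L,(z,0)}$ and $m\geq0$ we define
\[
J_{z,a}(P\Delta_L^{s-m})=\hbar^{-N_Ls}\int_{z+V_\R}P\,|\Pi_L|^{2(s-m)+1}e^{-g_{z,a}/\hbar}\,dv.
\]
The integral is understood formally. We expand $P$, and the factors $e^{-a_iq_i/\hbar}$ with $d_i>2$, into power series. We then integrate term by term for $\operatorname{Re}s\gg0$, and continue meromorphically in $s$.

Each term is evaluated by \eqref{eq:heat} with $\kappa=s-m+1/2$, after rescaling the irreducible summands of $L^\perp$. A factor $q_i/\hbar$ with $d_i>2$ raises the exponent of $\hbar$ by $(d_i-2)/2>0$. We therefore get a Laurent series in $\hbar^{1/2}$, and (L3) holds. For polynomial $P$, the coefficients are holomorphic in $(z,a)$.

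The Jacobian of $(x,q)$ is a constant multiple of $\Pi_L$. So the measure $|\Pi_L|\,dv$ pushes forward to a multiple of $dx\,dq$, on a region whose boundary lies in $\{\Delta_L=0\}$. For $\operatorname{Re}s\gg0$, integration by parts produces no boundary terms, and (L1) follows. Differentiation in $\hbar$ gives the remaining identity in Lemma~\ref{lem:pole}, with $N=N_L$.

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
The characteristic cycle was found in Section~\ref{subsec:cc}. The coefficients of $J_{z,a}(P\Delta_L^{s-m})$ are products of $\mc I(s-m+1/2)$ with entire functions of $s$. For $P=1$, the entire function in the leading coefficient has no zeros. The hypotheses of Lemma~\ref{lem:pole} therefore hold with $\nu=e_L$, and $w_{\Lambda_L}=n+e_L$.
\end{proof}

\subsection{The Hodge ideals}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $u=\varphi/\Delta^{k+1}$ and $u_L=\varphi/\Delta_L^{k+1}$. These differ by a unit at the general point of $L\times\{0\}$. The map $\Phi_{z,a}=(s^{e_L}J_{z,a})|_{s=0}$ is a non-zero Laplace functional. We claim that $u\in F_kM$ if and only if for every flat $L$ we have
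\begin{equation}\label{eq:criterion}
\val\Phi_{z,a}(u_L)\geq\frac{n-e_L}{2}-k\quad\mbox{for general }(z,a).
\end{equation}
If $u\in F_kM$, then \eqref{eq:criterion} follows from Lemma~\ref{lem:laplace}(b) and Theorem~\ref{thm:weights}. If instead $\lev(u)=l>k$, then the support of the symbol of $u$ contains some $\Lambda_L$, and the same is true for $u_L$. Lemmas~\ref{lem:vary} and~\ref{lem:laplace}(b) give $\val\Phi_{z,a}(u_L)=(n-e_L)/2-l$ for general $(z,a)$, so \eqref{eq:criterion} fails. This proves the claim.

The coefficients of $\Phi_{z,a}(u_L)$ are holomorphic in $(z,a)$, so \eqref{eq:criterion} says that certain of them vanish identically. We test this on their Taylor series at the point $a^0$ given by $a_i^0=1$ for the quadratic $q_i$, and $a_i^0=0$ for the others. At this point $g_{z,a^0}(z+v)=|v|^2$. For a multi-index $b$, formula \eqref{eq:heat} with $\kappa=s-k-1/2$ gives
\[
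\pd_a^b\,\Phi_{z,a}(u_L)\Big|_{a=a^0}=(-\hbar)^{-|b|}\,\Phi_{z,a^0}(q^bu_L)=\pm C\,\hbar^{\,n/2-(k+1/2)N_L-|b|}\sum_{j\geq0}\frac{\hbar^j}{4^jj!}\,\bigl(D_{L,k}^{\,j}(q^b\varphi)\bigr)(z).
\]
Here $C\neq0$, because $\mc I$ has a pole of order exactly $e_L$ at $-k-1/2$. Thus \eqref{eq:criterion} holds if and only if $D^{\,j}_{L,k}(q^b\varphi)$ vanishes on $L$ whenever
\[
\frac n2-\Bigl(k+\frac12\Bigr)N_L-|b|+j<\frac{n-e_L}2-k,
\]
that is, whenever $j<|b|+(N_L-1)k+(N_L-e_L)/2$. Since $\mathfrak m_L^i$ is spanned by the monomials $q^b$ with $|b|\geq i$, this is condition \eqref{eq:disc}.
\end{proof}

\end{document}
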